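# Theta functions on Gieseker stacks over the integers: vanishing, base change and factorization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kausz proved a canonical factorization of generalized theta functions on the stack of Gieseker bundles, for an irreducible curve with one node in characteristic zero. We treat all pointed nodal curves, all cohomological degrees and all characteristics. Higher cohomology vanishes, theta functions form a vector bundle on $\overline{\mathcal M}_{g,m}$ over $\mathbb Z$, and they factorize canonically at every node. In particular, the Verlinde formula for vector bundles holds on every smooth curve in every characteristic.

## 1. Introduction

Fix a rank $n\ge1$ and a level $\kappa\ge1$. Let $\mathcal C\to S$ be a proper flat family of nodal curves. A *Gieseker bundle* over an $S$-scheme $T$ consists of a map $h:\mathcal C'\to\mathcal C_T$ of families of nodal curves and a rank $n$ bundle $E$ on $\mathcal C'$, such that on each geometric fibre:

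- $h$ contracts chains of projective lines inserted at some of the nodes, and is an isomorphism elsewhere;
- on each contracted line, $E\cong\mathcal O(1)^a\oplus\mathcal O^{n-a}$ with $a\ge1$;
- no nonzero section of $E$ on a contracted chain vanishes at both ends.

Let $\mathcal G(\mathcal C/S)$ be the stack of Gieseker bundles of all degrees, and put $\Theta=\det R\Gamma(E)^{-1}$.

For $\lambda=(\lambda_1\ge\dots\ge\lambda_n)\in\mathbb Z^n$, let $\nabla_\lambda$ be the induced (Schur) module of $GL_n$. We say that $\lambda$ has *level at most $\kappa$* if $\lambda_1-\lambda_n\le\kappa$. Given disjoint sections $x_1,\dots,x_m$ in the smooth locus and weights $\lambda^1,\dots,\lambda^m$ of level at most $\kappa$, put
$$\mathcal L=\Theta^\kappa\otimes\bigotimes_i\nabla_{\lambda^i}(E_{x_i}).$$

### Previous results

In characteristic zero, for an irreducible curve with one node and $m=0$, Kausz [Ka] decomposed $H^0(\mathcal G,\mathcal L)$ canonically. He also proved local freeness in a one-parameter smoothing, using the Verlinde formula.

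On coarse moduli spaces, factorization at one node is due to Narasimhan–Ramadas [NR] and Sun [Su]. Vanishing theorems for curves with at most one node are in Sun–Zhou [SZ1]. Conformal blocks form vector bundles with factorization on $\overline{\mathcal M}_{g,m}$ [TUY], and they agree with theta functions for simply connected groups [BL, BF]. Teleman [Te1] proved vanishing on the stack of $G$-bundles. Finiteness theorems for K-theoretic invariants of Gieseker bundles are in [FTT] for rank one and in [HH] for higher rank. These are characteristic zero results.

In characteristic $p$, the best results I know are the Frobenius splitting theorems of Mehta–Ramadas [MR] in rank two and Sun–Zhou [SZ2] for $p>3n$. They give vanishing on coarse moduli spaces for a *generic* pointed curve.

### New results

**Theorem A.** *Let $S=\operatorname{Spec}B$ for an arbitrary ring $B$, and let $\mathcal C/S$ have connected geometric fibres of genus $g$. Then $H^i(\mathcal G(\mathcal C/S),\mathcal L)=0$ for $i>0$. The module $H^0(\mathcal G(\mathcal C/S),\mathcal L)$ is finite projective and commutes with every base change. Its rank depends only on $g,n,\kappa$ and the weights.*

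Let $\Lambda$ be the set of $\mu$ with $\kappa-1\ge\mu_1\ge\dots\ge\mu_n\ge0$, and put $\mu^c=(\kappa-\mu_n,\dots,\kappa-\mu_1)$.

**Theorem B.** *Let $C$ be any pointed nodal curve over an algebraically closed field of characteristic $p\ge0$. Let $\tilde C$ be its normalization at one node, with preimages $p_1,p_2$. Then $H^0(\mathcal G(C),\mathcal L)$ has a canonical finite filtration with*
$$\operatorname{gr}H^0(\mathcal G(C),\mathcal L)=\bigoplus_{\mu\in\Lambda}H^0\big(\mathcal G(\tilde C),\ \mathcal L\otimes\nabla_\mu(E_{p_1})\otimes\nabla_{\mu^c}(E_{p_2})\big).$$
*The filtration splits canonically if $p=0$ or $p\ge n+\kappa-1$.*

The case $p=0$, $m=0$, with $\tilde C$ smooth and connected, is Kausz's theorem; $\Lambda$ is his set $A'$. For $0<p<n+\kappa-1$ I obtain the filtration and do not claim a canonical splitting.

**Corollary C.** *Let $C$ be any smooth connected curve of genus $g$ over any algebraically closed field. On the stack of rank $n$ bundles with a fixed determinant of degree $n(g-1)$, the bundle $\Theta^\kappa$ has no higher cohomology, and*
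$$h^0(\Theta^\kappa)=\Big(\frac n{n+\kappa}\Big)^g\sum_{\substack{I\subset\{1,\dots,n+\kappa\}\\|I|=n}}\ \prod_{s\in I,\ t\notin I}\Big|2\sin\frac{\pi(s-t)}{n+\kappa}\Big|^{g-1}.$$
*For $m=0$, the rank in Theorem A is $(\kappa/n)^g$ times this number.*

### Method

The main step is vanishing on a smooth curve (§3). Witten [Wi] related Verlinde numbers to maps into a Grassmannian. Marian–Oprea [MO], following Belkale [Be], realized them as lengths of finite Quot schemes. We compare the cohomology itself with that of a Quot scheme.

As in work of Teleman [Te2] and Halpern-Leistner [HL], we study local cohomology along strata. Here it vanishes for different reasons. On most strata, Hecke modifications push it into arbitrarily high degree. On the others, it is built from nontrivial degree zero line bundles on the Jacobian.

For factorization we use Bhosle's generalized parabolic bundles, as in [NR, Su], and a version of Kausz's triangularity argument.

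## 2. Conventions and standard facts

Write $\mathsf d(G)=\det R\Gamma(C,G)$ for a family of sheaves $G$. In §3 we ignore tensor factors that are constant lines.

**(2.1)** If a stack is an increasing union of open substacks $U_j$, its derived global sections are $R\lim R\Gamma(U_j,-)$.

**(2.2)** Scalar automorphisms grade complexes on a moduli stack of sheaves by *central weight*. The bundle $E_x$ has weight $1$, and $\Theta$ has weight $-\chi(E)$. Only weight zero contributes to cohomology. On a disconnected curve there is one weight for each connected component.

**(2.3)** For $C$ smooth and connected, the locus $\{\mu_{\min}(E)\ge-c\}$ is a quasi-compact open in the smooth stack $\mathrm{Bun}_n^d$. A Harder–Narasimhan stratum has codimension $\sum_{i<j}n_in_j(\mu_i-\mu_j+g-1)$. So the codimension of the complement tends to infinity with $c$, uniformly in the curve and the field. By depth, each cohomology group of a vector bundle is computed on such an open. It therefore satisfies flat base change and the Künneth formula.

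**(2.4)** We use these facts in arbitrary characteristic. Put $\rho=(n-1,\dots,0)$.

(a) Dominant line bundles on a flag variety have no higher cohomology, and the products $\nabla_\alpha\otimes\nabla_\beta\to\nabla_{\alpha+\beta}$ are surjective [Ja, II.4.5, II.14.20].

(b) Every composition factor of $H^q(GL_n/B,\mathcal O(\mu-\rho))$ has highest weight at most $\mu^+-\rho$, where $\mu^+$ is the dominant rearrangement of $\mu$ [Ja, II.6.13].

(c) $\operatorname{Sym}(M\otimes M')$ has a natural filtration with quotients $\nabla_\alpha M\otimes\nabla_\alpha M'$. This quotient is spanned by products of minors whose sizes are the column lengths of $\alpha$ [ABW, III.1.4].

(d) If $E_1,E_2$ have rank $n$, then $\nabla_{(l^n,0^n)}(E_1\oplus E_2)$ has a natural filtration with quotients $\nabla_\mu E_1\otimes\nabla_{(l-\mu_n,\dots,l-\mu_1)}E_2$, for $l\ge\mu_1\ge\dots\ge\mu_n\ge0$ [ABW, II.4.11].

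**Lemma 2.5.** *Let $R$ be a regular noetherian ring of finite dimension. If a complex $\mathsf C$ satisfies $\mathsf C\otimes^Lk(\mathfrak p)\in D^{\ge j}$ for every prime $\mathfrak p$, then $\mathsf C\otimes^LM\in D^{\ge j}$ for every module $M$.*

*Proof.* The property passes to extensions and filtered colimits, so it suffices to treat $M=R/\mathfrak p$. Use noetherian induction and the sequence $0\to R/\mathfrak p\to k(\mathfrak p)\to M'\to0$, in which $M'$ is supported on strictly larger primes. ∎

## 3. Vanishing on a smooth curve

Let $C$ be smooth and connected over an algebraically closed field $k$, with canonical bundle $\omega$. Put $\mathcal B=\mathrm{Bun}_n^d$.

**Theorem 3.1.** *$H^i(\mathcal B,\mathcal L)=0$ for $i>0$.*

We first prove a twisted version. For any line bundle $A$ on $C$, put
$$L=\Theta^\kappa\otimes\mathsf d(\det E\otimes A)^{-1}.$$

**Proposition 3.2.** *If $\kappa\ge\lambda^i_1\ge\dots\ge\lambda^i_n\ge0$ for all $i$, the cohomology of $L\otimes\bigotimes_i\nabla_{\lambda^i}(E_{x_i}^\vee)$ on $\mathcal B$ is finite-dimensional and concentrated in degree zero.*

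### 3.1. A generic bundle

Consider the stack of bundles of rank $n+\kappa$ and degree $(2\kappa+1)(g-1)-\deg A$, with full flags at the $x_i$. Take a smooth morphism to it from an integral variety, and extend the ground field to the function field of that variety. Let $V$ be the resulting generic flagged bundle.

The determinant map is smooth, so
$$P=\omega^{\kappa+1}\otimes A^{-1}\otimes(\det V)^{-1}$$
is a generic line bundle of degree $g-1$. Hence $H^0(C,P)=0$. By Riemann–Roch, the central weight of $L$ is
$$\delta=n\deg V-(n+\kappa)d-n\kappa(g-1)=\chi(E,V)-\chi(E,E).$$

Deformations of an injection $I\to V$, with both bundles varying, are governed by the complex
$$\mathcal End\,I\oplus\mathcal End\,V\longrightarrow\mathcal Hom(I,V).\tag{3.1}$$
Its cokernel is torsion, so its $\mathbb H^2$ vanishes. The derived stack of injections is therefore smooth of the expected dimension. It follows that, for our generic $V$, the derived Quot scheme $\mathrm{Quot}_{s,e}$ of subsheaves of rank $s$ and degree $e$ is an ordinary regular projective scheme, possibly empty.

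### 3.2. Comparison with the Quot scheme

Let
$$\mathcal X=\operatorname{Spec}_{\mathcal B}\operatorname{LSym}\big(R\mathrm{Hom}(E,V)^\vee\big)$$
be the derived stack of pairs $(E,\phi:E\to V)$. Over a quasi-compact open of $\mathcal B$, represent $R\mathrm{Hom}(E,V)$ by vector bundles $\mathsf A^0\to\mathsf A^1$. Then $\mathcal X$ is the zero locus of a section of $\mathsf A^1$ on the smooth stack $\mathcal Y=\operatorname{Tot}\mathsf A^0$, with the Koszul complex as structure sheaf. The open locus where $\phi$ is injective is $\mathrm{Quot}:=\mathrm{Quot}_{n,d}$.

Call a bundle $W$ on $\mathcal B$ *polynomial* if it comes from a finite-dimensional representation of $\prod_iGL(E_{x_i}^\vee)$ whose torus weights have nonnegative entries.

**Proposition 3.3.** *For polynomial $W$, the restriction $R\Gamma(\mathcal X,L\otimes W)\to R\Gamma(\mathrm{Quot},L\otimes W)$ is an isomorphism.*

*Proof.* **Step 1: the strata.** Stratify the classical truncation of $\mathcal X$ by flattening $\operatorname{coker}\phi$. The stratum $\Sigma=\Sigma_{r,e}$ classifies extensions
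$$0\to K\to E\to I\to0,\qquad \operatorname{rk}K=r,\qquad(I\subset V)\in\mathrm{Quot}_{n-r,e}.$$
It is smooth and quasi-compact over $\mathrm{Bun}_r^{d-e}\times\mathrm{Quot}_{n-r,e}$, hence regular.

For each $r$, the degree $e$ is bounded above. So the lexicographic order on $(r,-e)$ well-orders the strata. Initial segments are open, by semicontinuity of the Hilbert polynomial of the cokernel. By (2.1), it suffices to show that the local cohomology of $L\otimes W$ along each $\Sigma$ with $r\ge1$ vanishes.

The normal complex of $\iota:\Sigma\to\mathcal X$ is
$$\mathsf N=T_{\Sigma/\mathcal X}[1]=R\mathrm{Hom}(K,V/I).$$
Indeed, moving $K$ inside $E$ contributes $R\mathrm{Hom}(K,I)$, the equation $\phi|_K=0$ contributes $R\mathrm{Hom}(K,V)$, and $\mathsf N$ is the cone of the map between them. Put
$$\mathsf N_j=(\operatorname{LSym}^j\mathsf N^\vee)^\vee,\qquad\mathcal F_j=L\otimes W\otimes\det\mathsf N\otimes\mathsf N_j.$$
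These are perfect complexes of Tor-amplitude in $[0,j]$.

**Step 2: reduction to the statement**
$$R\Gamma(\Sigma,\mathcal F_j)=0\quad\text{for all }j\ge0.\tag{3.2}$$

Work over a quasi-compact open $U\subset\mathcal B$, in an open of $\mathcal X$ where $\Sigma$ is closed. We use the derived adic filtration $\mathrm{Fil}^\bullet\mathcal O_{\mathcal X}$ along $\Sigma$. It is obtained by left Kan extension from the adic filtrations of the surjections $\mathbb Z[x,y]\to\mathbb Z[x]$ in finite sets of variables. It commutes with base change, and $\operatorname{gr}^j=\iota_*\operatorname{LSym}^j\mathsf N^\vee$ [Ma, Cor. 3.54].

On a smooth chart of $\mathcal Y$, let $f_1,\dots,f_b$ be the equations of $\mathcal X$ and let $\mathbf g$ be a regular sequence defining $\Sigma$. Write $\mathbf f=H\mathbf g$ for a matrix $H$. In the universal case, where the entries of $H$ and $\mathbf g$ are variables, the Koszul algebra is a derived symmetric algebra over $\mathbb Z[H]$ and the filtration is by degree. By base change, the filtration on our Koszul complex $\mathcal K$ is
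$$\mathrm{Fil}^j=\bigoplus_l(\mathbf g)^{j-l}\otimes\textstyle\bigwedge^l\mathcal O^b.$$
Thus $\mathrm{Fil}^{j+b}\subset(\mathbf g)^j\mathcal K\subset\mathrm{Fil}^j$. Consequently $\operatorname{colim}_jR\mathcal Hom_{\mathcal X}(\mathcal O/\mathrm{Fil}^j,\mathcal O)$ is the local cohomology complex along $\Sigma$.

Koszul duality for $\Sigma\to\mathcal Y$ and $\mathcal X\to\mathcal Y$ gives $\iota^!\mathcal O=\det\mathsf N[-\operatorname{rk}\mathsf N]$. So over $U$ the local cohomology complex of $L\otimes W$ has an exhaustive increasing filtration with quotients $\iota_*\mathcal F_j[-\operatorname{rk}\mathsf N]$.

Assume (3.2) and fix $q$. For large $U$, the complement of $\Sigma|_U$ in $\Sigma$ has codimension greater than $q+1$, by (2.3). Then $H^{\le q}(\Sigma|_U,\mathcal F_j)=0$ for all $j$ simultaneously. Over $U$, cohomology commutes with the colimit, so the local cohomology vanishes in degrees at most $q+\operatorname{rk}\mathsf N$. Passing to the limit over $U$ and letting $q$ grow completes the reduction.

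**Step 3: proof of (3.2) for $r\ge2$.** Fix an integer $M$. Near any point of $\mathrm{Quot}_{n-r,e}$, we can choose distinct points $y_1,\dots,y_M\in C(k)$, different from the $x_i$, at which $V/I$ is locally free. Restrict $\Sigma$ to any open of the Quot scheme on which this holds. We show that
$$H^i(\Sigma,\mathcal F_j)=0\quad\text{for }i<M(r-1).\tag{3.3}$$
Such opens form a basis, so the Leray spectral sequence gives (3.3) globally. Since $M$ is arbitrary, (3.2) follows.

Let $\mathcal H\to\Sigma$ classify modifications $K\subset K'$ with $K'/K=\bigoplus_s\ell_s$, where $\ell_s$ has length one at $y_s$. This is a product of projective bundles, so pullback to $\mathcal H$ preserves cohomology.

Pushout gives an extension $0\to K'\to E'\to I\to0$. Let $\Sigma'$ be the stack of these extensions. To recover $E$ from $E'$, one chooses one-dimensional quotients $E'_{y_s}\to\ell_s$ that are nonzero on $K'_{y_s}$. Thus $\mathcal H\to\Sigma'$ factors as
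$$\mathcal H\xrightarrow{\ a\ }\prod_s\mathbb P(K'_{y_s})\xrightarrow{\ b\ }\Sigma'.$$
Here $\ell_s=\mathcal O_s(1)$, and $a$ is a torsor under $\bigoplus_s\mathcal Hom(I_{y_s},\ell_s)$.

Each factor of $\mathcal F_j$ is pulled back along $a$, and we record its dependence on the $\ell_s$.

- The bundles $W$ and $\mathsf d(\det E\otimes A)$ come from $\Sigma'$, since $\det E=\det E'(-\sum y_s)$.
- We have $\Theta(E)^\kappa=\Theta(E')^\kappa\otimes\bigotimes_s\ell_s^\kappa$.
- There is a triangle $\mathsf N'\to\mathsf N\to\bigoplus_s\ell_s^{-1}\otimes(V/I)_{y_s}$, where $\mathsf N'=R\mathrm{Hom}(K',V/I)$. Since $V/I$ has rank $\kappa+r$, the bundle $\det\mathsf N$ contributes $\bigotimes_s\ell_s^{-\kappa-r}$.
- The same triangle filters $\mathsf N_j$, with quotients $\mathsf N'_{j-l}\otimes\Gamma^l\big(\bigoplus_s\ell_s^{-1}\otimes(V/I)_{y_s}\big)$. Here $\Gamma^l$ denotes divided powers.

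Moreover, $a_*\mathcal O$ has an increasing filtration with associated graded $\operatorname{Sym}\big(\bigoplus_sI_{y_s}\otimes\ell_s^{-1}\big)$. So $a_*\mathcal F_j$ has an exhaustive increasing filtration whose quotients are sums of terms
$$b^*\mathcal F'\otimes\bigotimes_s\mathcal O_s(-r-c_s),\qquad c_s\ge0,\quad\mathcal F'\in D^{\ge0}(\Sigma').$$
On $\mathbb P^{r-1}$, the bundle $\mathcal O(-r-c_s)$ has cohomology only in degree $r-1$. Hence $Rb_*a_*\mathcal F_j\in D^{\ge M(r-1)}$, which proves (3.3).

**Step 4: proof of (3.2) for $r=1$.** Now $\Sigma$ is flat and quasi-compact over a regular Quot scheme. By Lemma 2.5 it suffices to work over a geometric point $I\subset V$. Let $\mathcal P$ be the Picard stack of line bundles $K$ of degree $d-e$.

For a line bundle $M=\mathcal O(\sum a_yy)$, put $\langle K,M\rangle=\bigotimes_yK_y^{a_y}$. For a fixed perfect complex $G$ on $C$ we have
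$$\mathsf d(K\otimes G)=\mathsf d(K)^{\operatorname{rk}G}\otimes\langle K,\det G\rangle.$$
Serre duality gives $\det\mathsf N=\mathsf d(K\otimes(V/I)^\vee\otimes\omega)$, with the derived dual. Therefore
$$L=\mathsf d(K)^{-\kappa-1}\otimes\langle K,\det I\otimes A\rangle^{-1},\qquad\det\mathsf N=\mathsf d(K)^{\kappa+1}\otimes\langle K,\omega^{\kappa+1}\otimes\det(V/I)^{-1}\rangle,$$
and so
$$L\otimes\det\mathsf N=\langle K,P\rangle.\tag{3.4}$$

Let $\mathcal A$ be the triangulated category generated by the complexes
$$R\mathrm{pr}_{\mathcal P*}\big(\mathrm{Nm}_{\mathcal D}(K)^{-1}\otimes\mathcal M\big),$$
where $T$ is a smooth projective variety, $\mathcal D\subset C\times T$ is a relative effective divisor, and $\mathcal M$ is a line bundle on $T$. By Künneth, $\mathcal A$ is closed under tensor products. We claim that
$$R\Gamma(\mathcal P,\langle K,P\rangle\otimes\mathcal F)=0\quad\text{for }\mathcal F\in\mathcal A.\tag{3.5}$$
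To see this, push forward to $T$ first. The fibre at $t$ is $R\Gamma(\mathcal P,\langle K,P(-\mathcal D_t)\rangle)$. If $\deg P(-\mathcal D_t)\ne0$, it vanishes by (2.2). Otherwise $P(-\mathcal D_t)$ is nontrivial, because $H^0(P)=0$. It then defines a nontrivial algebraically trivial line bundle on the Jacobian, which has no cohomology.

Call a bundle on $\mathcal P$ *good* if all its divided powers lie in $\mathcal A$. By the Koszul complexes, its exterior and symmetric powers then lie in $\mathcal A$ too. Extensions of good bundles are good, and $K_y^{-1}$ is good.

The bundle $H^0(K^{-1}M)$ is good when $M$ has large degree. Indeed, for the universal divisor on the symmetric power $C^{(l)}$,
$$\Gamma^lH^0(K^{-1}M)=R\Gamma\big(C^{(l)},\mathrm{Nm}_{\mathcal D}(K^{-1}M)\big).$$
To check this in any characteristic, cover $C^{(l)}$ by the opens $(C\setminus y_s)^{(l)}$, for $0\le s\le l$. As $H^1(K^{-1}M)=0$, the sections on $C\setminus\{y_s:s\in J\}$ split compatibly as $H^0\oplus\bigoplus_{s\in J}R_s$. A monomial of degree $l$ omits some $R_s$. So in the Čech complex only the monomials in $H^0$ contribute cohomology.

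For any fixed coherent sheaf $G$, take a large reduced divisor $D$ avoiding its torsion. The complex
$$H^0(K^{-1}G(D))\to H^0(K^{-1}G(D)|_D)$$
represents $R\Gamma(K^{-1}G)$. Both terms are good, as one sees by filtering $G$ by line bundles and skyscrapers.

Taking $G=V/I$ shows that $\mathsf N_j\in\mathcal A$. Taking $G=I\otimes\omega$ gives good bundles $\mathsf B^0\to\mathsf B^1$. By Serre duality, the stack of extensions is $[\mathsf B^{0\vee}/\mathsf B^{1\vee}]$ over $\mathcal P$. The direct image of its structure sheaf is the bar complex, whose term in degree $q\ge0$ is $\operatorname{Sym}\mathsf B^0\otimes(\operatorname{Sym}\mathsf B^1)^{\otimes q}$. Each term is a direct sum of objects of $\mathcal A$.

Finally, since $W$ is polynomial, it is filtered on $\Sigma$ by line bundles $\bigotimes_iK_{x_i}^{-b_i}$ with $b_i\ge0$. These lie in $\mathcal A$. Now (3.4) and (3.5) give (3.2). ∎

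### 3.3. Proof of Proposition 3.2

The summand $\operatorname{LSym}^a$ of $\mathcal O_{\mathcal X}$ has central weight $a\ge0$ on $\mathcal B$. So for polynomial $W$ of central weight $-w$, Proposition 3.3 and (2.2) give
$$R\Gamma(\mathrm{Quot},L\otimes W)=\begin{cases}R\Gamma(\mathcal B,L\otimes W)&\text{if }w=\delta,\\0&\text{if }w<\delta.\end{cases}\tag{3.6}$$
By (2.2) we may assume that $\sum_i|\lambda^i|=\delta$.

Let $\mathrm{Fl}\to\mathrm{Quot}$ parametrize full flags $E^1_i\subset\dots\subset E^n_i=E_{x_i}$. For a tuple of weights $\mu$, put $\mathcal O(\mu)=\bigotimes_{i,j}(E_i^j/E_i^{j-1})^{-\mu^i_j}$.

Let $Z\subset\mathrm{Fl}$ be the locus where, for all $i,j$, the space $\phi(E_i^j)$ lies in the member of the flag of $V_{x_i}$ of codimension $\lambda^i_j+n-j$. These members exist because $\lambda^i_1\le\kappa$. The locus $Z$ is the zero scheme of a section of a quotient bundle $\mathcal R$ of $\bigoplus_i\mathcal Hom(E_{x_i},V_{x_i})$. This bundle is filtered by the line bundles $(E_i^j/E_i^{j-1})^{-1}$, with multiplicities $\lambda^i_j+n-j$. In particular $\det\mathcal R=\mathcal O(\lambda+\rho)$.

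The expected dimension of $Z$ is
$$\delta+m\binom n2-\sum_i\Big(|\lambda^i|+\binom n2\Big)=0.$$
The version of (3.1) that respects the flags and incidence conditions is still generically surjective. So the corresponding universal stack is smooth of the expected dimension. Since the flagged bundle $V$ is generic, $Z$ is finite.

Consider the Koszul complex
$$L\otimes\mathcal O(-\rho)\otimes[\mathcal O\to\mathcal R\to\dots\to\det\mathcal R],$$
with its last term in degree zero. Its cohomology sheaves are supported on $Z$, so its hypercohomology vanishes in positive degrees.

Every term but the last is filtered by bundles $L\otimes\mathcal O(\mu-\rho)$, with all $\mu^i_j\ge0$ and $\sum_i|\mu^i-\rho|<\delta$. By (2.4b), the higher direct images of $\mathcal O(\mu-\rho)$ on $\mathrm{Quot}$ are polynomial, since $\nu\le\mu^+-\rho$ implies $\nu_n\ge\mu^+_n\ge0$. By (3.6), these terms have no cohomology.

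By (2.4a) and (3.6), the last term computes $R\Gamma(\mathcal B,L\otimes\bigotimes_i\nabla_{\lambda^i}(E^\vee_{x_i}))$. This complex is therefore concentrated in degree zero. It is finite-dimensional because $\mathrm{Fl}$ is projective. ∎

### 3.4. Proof of Theorem 3.1

We return to the field $k$, and may assume that $\mathcal L$ has central weight zero. Let $J^d$ be the Picard variety of degree $d$, let $J=J^0$, and let $\mathcal B_\xi$ be a fibre of $\det:\mathcal B\to J^d$. By (2.3), the sheaves $\mathcal V^i=R^i\det_*\mathcal L$ are quasi-coherent and commute with flat base change.

Base change along $\tau:J\to J^d$, $M\mapsto\xi M^n$, turns $\mathcal B$ into $\mathcal B_\xi\times J$. By the seesaw principle,
$$\tau^*\mathcal V^i=H^i(\mathcal B_\xi,\mathcal L)\otimes\mathcal M,\tag{3.7}$$
where $\mathcal M$ is numerically $\kappa n$ times the principal polarization. Also, $\tau_*\mathcal O$ is an iterated extension of algebraically trivial line bundles, because the simple modules of the commutative group scheme $J[n]$ are characters.

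Let $\alpha$ range over either all algebraically trivial line bundles on $J^d$ or all translates of the theta bundle. Suppose $j$ is the largest integer with $H^j(\mathcal V^i\otimes\alpha)\ne0$ for some such $\alpha$. Let $\beta$ be the last quotient in the filtration of $\tau_*\mathcal O$. By maximality of $j$, the map
$$H^j(\mathcal V^i\otimes\alpha\beta^{-1}\otimes\tau_*\mathcal O)\to H^j(\mathcal V^i\otimes\alpha)$$
is surjective. Ample line bundles on $J$ have no higher cohomology, so (3.7) forces $j=0$. Hence, in both cases,
$$H^i(\mathcal B,\mathcal L\otimes{\det}^*\alpha)=H^0(J^d,\mathcal V^i\otimes\alpha).$$

If $\alpha$ is a translate of the theta bundle, then $\mathcal L\otimes\det^*\alpha$ has the form treated in Proposition 3.2. Indeed, powers of $\det E_{x_i}$ can be absorbed into $A$. Using the filtration of $\tau_*\mathcal O$ again, $H^0(J,\tau^*(\mathcal V^i\otimes\alpha))$ is finite-dimensional, and zero for $i>0$. By (3.7), the same holds for $H^i(\mathcal B_\xi,\mathcal L)$.

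Thus $\mathcal V^i=0$ for $i>0$, and taking $\alpha=\mathcal O$ proves the theorem. ∎

Taking Euler characteristics in (3.7) also gives the Donagi–Tu relation in every characteristic:
$$h^0(\mathcal B,\mathcal L)=(\kappa/n)^g\,h^0(\mathcal B_\xi,\mathcal L).\tag{3.8}$$

## 4. From Gieseker bundles to torsion-free sheaves

Let $\mathcal T(\mathcal C/S)$ be the stack of flat families of torsion-free sheaves of rank $n$ on every component. The same formula defines $\mathcal L$ on $\mathcal T$.

Let $\mathcal Z_a$ be the scheme of triples $(X,Y,t)$, where $X:M_1\to M_2$ and $Y:M_2\to M_1$ are maps of free modules of rank $a$ with $XY=YX=t$. Over a ring $R$, such a triple defines a module $F(X,Y)$ over $R[[u,v]]/(uv-t)$. It is generated by $M_1\oplus M_2$, with relations $vm_1=Xm_1$ and $um_2=Ym_2$. The module $F(1,t)$ is free of rank one.

We quote four results, all valid in every characteristic.

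- **Faltings [Fa, §3].** The versal deformation space of a torsion-free sheaf is formally smooth over a product of schemes $\mathcal Z_a$, one for each node, with $t$ the smoothing parameter of that node. The completed stalk of the versal family at the node is the sum of $F(X,Y)$ and a free module.
- **Strickland [St].** Over a field, the scheme $Z_a=\{XY=YX=0\}$ is reduced.
- **Brion–Kumar [BK, Cor. 6.2.8].** A normal equivariant embedding of a reductive group has a resolution $f$ with $Rf_*\mathcal O=\mathcal O$.
- **Chatzistamatiou–Rülling [CR, Thm. 1].** Smooth varieties over a perfect field that are properly birational over a base have isomorphic higher direct images of $\mathcal O$ on that base.

Over an algebraically closed field, each point of $Z_a$ is equivalent to a diagonal pair with entries $(1,0)$, $(0,1)$ or $(0,0)$. So it lies in the closure of $\{t\ne0\}=GL_a\times\mathbb G_m$. Since $Z_a$ is reduced, $\mathcal Z_a$ is flat over $k[t]$, integral and normal. It is thus a normal equivariant embedding of $GL_a\times\mathbb G_m$. The same argument, with a prime number in place of $t$, shows flatness over $\mathbb Z$ and hence over $\mathbb Z[t]$. Therefore $\mathcal T$ is flat over $S$.

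**Proposition 4.1.** *The map $\psi:\mathcal G\to\mathcal T$, $E\mapsto h_*E$, satisfies $\psi^*\mathcal L=\mathcal L$ and $R\psi_*\mathcal O=\mathcal O$.*

*Proof.* On a contracted chain, $E$ splits into line bundles. The Gieseker conditions say that each summand has multidegree zero or a unit vector, and that every unit vector occurs. It follows that $R^1h_*E=0$, that $h_*E$ is flat and commutes with base change, and that its fibres are torsion-free. So $\psi$ is defined and $\psi^*\mathcal L=\mathcal L$.

Étale locally, we may add sections of weight zero to make the family stable. First suppose that $S$ is étale over $\overline{\mathcal M}_{g,m}$. Then $\mathcal G$ is étale over the stack of bundles on pointed nodal curves, so it is smooth over $\mathbb Z$ and its locus of smooth curves is dense in every characteristic. It is flat over $S$, because each smoothing parameter of $\mathcal C$ is the product of those of the nodes above it.

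We check that $\psi$ is representable and proper, following Nagaraj–Seshadri [NS]. Put $F=h_*E$. The surjection $h^*F\to E$ gives a map $\mathcal C'\to\operatorname{Grass}_n(F)$. It is a closed immersion, since the summands above embed each chain in a product of lines. Over a chart of $\mathcal T$, this identifies $\mathcal G$ with an open subscheme of a projective Hilbert scheme.

By density, it remains to lift a family $F$ over a complete discrete valuation ring, with uniformizer $\varpi$, when the generic curve is smooth. At a node $uv=\varpi^e$, the Smith normal form of $X$ gives
$$F\cong\bigoplus_i(u,\varpi^{a_i}),\qquad0\le a_i\le e.$$
Take the partial resolution of this $A_{e-1}$ singularity that retains the exceptional curves numbered $a_i$, for $0<a_i<e$. Modulo torsion, the $i$-th summand pulls back to a line bundle of degree one on curve $a_i$ and degree zero on the others. So $E=h^*F/\text{torsion}$ is a Gieseker bundle. We have $h_*E=F$, since both have depth two and agree off the nodes. Thus $\psi$ is proper.

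Over each geometric point of $\operatorname{Spec}\mathbb Z$, the map $\psi$ is a resolution of singularities. By Faltings's theorem and Artin approximation, its target is smooth-locally a product of the varieties $\mathcal Z_a$. So [BK] and [CR] give $R\psi_*\mathcal O=\mathcal O$ there. By flatness and Nakayama's lemma, this holds over $\mathbb Z$. Both stacks are flat over $S$, so it persists after every base change. ∎

From now on we work with $\mathcal T$.

## 5. Factorization

Let $C$ be a nodal curve, possibly disconnected, over an algebraically closed field $k$. Let $\pi:\tilde C\to C$ be its normalization at one node. On $\mathcal T(\tilde C)$, write $E_i=E_{p_i}$.

Let $\mathrm{Gr}$ and $\mathrm{Gr}'$ be the Grassmann bundles of quotients $E_1\oplus E_2\to Q$ of rank $n$ and $n-1$. The formula $F=\ker(\pi_*E\to Q)$ defines representable maps of finite type
$$\gamma:\mathrm{Gr}\to\mathcal T(C),\qquad\gamma':\mathrm{Gr}'\to\mathcal T(C).$$
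Under either map, $\Theta(F)=\Theta(E)\otimes\det Q$.

For $i=1,2$, let $f_i:H_i\to\mathrm{Gr}$ classify line quotients $Q\to\ell$ that kill $E_{3-i}$. Put $E'=\ker(E\to E_i\to\ell)$ and $Q'=\ker(Q\to\ell)$. The pair $(E',Q')$ defines the same $F$, so we obtain $f_i':H_i\to\mathrm{Gr}'$ over $\mathcal T(C)$.

Over $\mathrm{Gr}'$, the stack $H_i$ classifies lines in $E_i'$ that map to zero in $Q'$. It is the zero locus of a section of $Q'(1)$ on a $\mathbb P^{n-1}$-bundle. Over $\mathrm{Gr}$, it is the zero locus of a section of $E_{3-i}^\vee(1)$ on $\mathbb P(Q)$. Both sections are regular: over each point of $\mathcal T(\tilde C)$, their zero loci are Grassmann bundles over projective spaces, of the expected dimension.

The two Koszul complexes give $Rf'_{i*}\mathcal O=\mathcal O$ and a triangle
$$\det E_{3-i}\otimes(\det Q)^{-1}\xrightarrow{\ \det\ }\mathcal O_{\mathrm{Gr}}\to Rf_{i*}\mathcal O.\tag{5.1}$$
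Pullback to $H_i$ therefore defines algebra maps $r_i:R\gamma_*\mathcal O\to R\gamma'_*\mathcal O$.

**Proposition 5.1.** *These direct images are sheaves, and the sequence*
$$0\to\mathcal O_{\mathcal T(C)}\to R\gamma_*\mathcal O\xrightarrow{\ r_1-r_2\ }R\gamma'_*\mathcal O\to0$$
*is exact.*

*Proof.* By flat base change we may use Faltings's local model with $t=0$. The module $F(X,Y)$ embeds in $M_1((u))\oplus M_2((v))$ by
$$m_1\mapsto(m_1,v^{-1}Xm_1),\qquad m_2\mapsto(u^{-1}Ym_2,m_2).$$
The lattices $E$ with $(u,v)E\subset F\subset E$ are exactly
$$(M_1[[u]]+u^{-1}U_1)\oplus(M_2[[v]]+v^{-1}U_2),$$
where $U_1,U_2$ are subbundles with $\operatorname{im}Y\subset U_1\subset\ker X$ and $\operatorname{im}X\subset U_2\subset\ker Y$.

Let $\tilde Z_{b,c}\to Z_a$ classify such pairs, of ranks $b$ and $c$. The quotient $E/F$ has rank $b+c$, and each free summand of $F$ adds one. So $\gamma$ and $\gamma'$ are modelled on the disjoint unions of the $\tilde Z_{b,c}$ with $b+c=a$ and $b+c=a-1$ respectively. The image of $\tilde Z_{b,c}$ is the reduced variety $Z_{b,c}\subset Z_a$ where $\operatorname{rk}Y\le b$ and $\operatorname{rk}X\le c$.

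The variety $\tilde Z_{b,c}$ is the vector bundle
$$\mathcal Hom(M_1/U_1,U_2)\oplus\mathcal Hom(M_2/U_2,U_1)$$
over a product of two Grassmannians. By (2.4c), its sheaf of functions is filtered with quotients
$$\big(\nabla_\alpha(M_1/U_1)\otimes\nabla_\beta U_1^\vee\big)\boxtimes\big(\nabla_\beta(M_2/U_2)\otimes\nabla_\alpha U_2^\vee\big),$$
where $\alpha$ has at most $c$ parts and $\beta$ has at most $b$ parts. These bundles are direct images of dominant line bundles on flag varieties.

By (2.4a), they have no higher cohomology. Their spaces of sections are quotients of the corresponding graded pieces of $k[X,Y]$, and these quotients do not depend on $(b,c)$. Hence
$$R\Gamma(\tilde Z_{b,c},\mathcal O)=k[Z_{b,c}].$$
Moreover, restriction to $Z_{b-1,c}$ kills exactly the pieces in which $\beta$ has $b$ parts. By (2.4c), its kernel is generated by the $b\times b$ minors of $Y$.

The map $r_1$ is restriction from $Z_{b,c}$ to $Z_{b-1,c}$, and $r_2$ is restriction to $Z_{b,c-1}$. So the sequence becomes
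$$0\to k[Z_a]\to\bigoplus_{b=0}^ak[Z_{b,a-b}]\to\bigoplus_{b=1}^ak[Z_{b-1,a-b}]\to0,$$
where the last map takes consecutive differences. That map is surjective, and the first map is injective because $Z_a$ is reduced.

Let $(s_b)$ lie in the kernel of the last map. Suppose that, after subtracting a polynomial, $s_0=\dots=s_{b-1}=0$. Then $s_b$ is a combination of $b\times b$ minors of $Y$. These minors vanish on all the earlier components, so we can subtract again to make $s_b=0$. Induction proves exactness. ∎

### Proof of Theorem B and of vanishing over a field

We prove $H^{>0}(\mathcal T(C),\mathcal L)=0$, for all markings and weights, by induction on the number of nodes. The smooth case is Theorem 3.1 together with the Künneth formula.

By (2.4a), the complex $\mathsf M=R\Gamma(\mathrm{Gr},\gamma^*\mathcal L)$ equals
$$R\Gamma\big(\mathcal T(\tilde C),\mathcal L\otimes\nabla_{(\kappa^n,0^n)}(E_1\oplus E_2)\big).$$
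Put $\mathsf M'=R\Gamma(\mathrm{Gr}',\gamma'^*\mathcal L)$. By (5.1), the fibre of $r_1:\mathsf M\to\mathsf M'$ is
$$\mathsf K=R\Gamma\big(\mathcal T(\tilde C),\mathcal L\otimes\det E_2\otimes\nabla_{((\kappa-1)^n,0^n)}(E_1\oplus E_2)\big).$$
By (2.4d) and induction, $\mathsf M$ and $\mathsf K$ are concentrated in degree zero. Hence so is $\mathsf M'$, and $r_1$ is surjective with kernel $\mathsf K$. The same facts show that $\mathsf K$ is canonically filtered, with the quotients listed in Theorem B.

Grade $\mathsf M$ and $\mathsf M'$ by degree in $E_1$, that is, by the action of $\mathbb G_m$ rescaling the map $E_1\to Q$. These gradings are finite. On $H_i$, the identification
$$\Theta(E)\otimes\det Q=\Theta(E')\otimes\det Q'$$
uses the isomorphism $E/E'\to\ell$. This isomorphism has degree one for $i=1$ and degree zero for $i=2$. So $r_1$ lowers degree by $\kappa$, while $r_2$ preserves it.

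The equation $(r_1-r_2)s=s'$ therefore reads
$$r_1(s_{j+\kappa})=r_2(s_j)+s'_j\quad\text{for all }j.$$
Since $r_1$ is surjective, it can be solved in order of increasing degree. Thus $r_1-r_2$ is surjective, and Proposition 5.1 gives
$$H^{>0}(\mathcal T(C),\mathcal L)=0,\qquad H^0(\mathcal T(C),\mathcal L)=\ker(r_1-r_2).$$

The lowest homogeneous component of an element of this kernel lies in $\mathsf K$. By the same recursion, every homogeneous element of $\mathsf K$ occurs in this way. So the filtration by lowest degree has associated graded $\mathsf K$. Refining it by (2.4d) gives the filtration of Theorem B.

Now suppose $p=0$ or $p\ge n+\kappa-1$. Every $\nabla_\mu$ of level at most $\kappa$ is then simple and equal to the Weyl module, so there are no extensions among these modules [Ja, II.5.6, II.4.13]. The filtration (2.4d) is multiplicity-free, hence splits uniquely. This gives a canonical graded projection $\mathsf M\to\mathsf K$ and a canonical decomposition of $\mathsf K$. The projection restricts to an isomorphism on $\ker(r_1-r_2)$, since it does so on associated graded spaces. ∎

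## 6. Families

It remains to prove finiteness and base change, which are not automatic because $\mathcal T$ is not quasi-compact.

Let $S=\operatorname{Spec}R$ be étale over $\overline{\mathcal M}_{g,m}$, so that $R$ is regular of finite dimension. Fix a relatively very ample $\mathcal O(1)$ on $\mathcal C$. By (2.2), we may restrict $\mathcal T$ to sheaves with $\kappa\chi(F)=\sum_i|\lambda^i|$.

**Lemma 6.1.** *There is an increasing exhaustion of $\mathcal T$ by quasi-compact opens $U_j$ such that $H^i(\mathcal T_s,\mathcal L)\to H^i(U_{j,s},\mathcal L)$ is an isomorphism for all $i\le j$ and all geometric points $s$ of $S$.*

*Proof.* We first bound multidegrees, and then instability.

For a component $v$ of a fibre, put $a_v=\deg\mathcal O(1)|_v$ and $w_v=\kappa^{-1}\sum_{x_i\in v}|\lambda^i|$. For a subcurve $D$, let $F^D\subset F$ be the largest subsheaf supported on $D$. Define
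$$\Delta(F)=\Big\{(z_v):\ \sum_vz_v=\chi(F),\ \ \sum_{v\subset D}z_v\ge\chi(F^D)\text{ for all }D\Big\},$$
$$\nu(F)=\min_{z\in\Delta(F)}\sum_v\frac{(z_v-w_v)^2}{a_v}.$$

The function $\nu$ is locally constructible. Under generization, components merge. Summing the corresponding coordinates maps the polytope of the special sheaf into that of the generic sheaf, as one sees by taking flat limits of the subsheaves $F^D$. By Cauchy–Schwarz, $\nu$ does not increase under generization. So $\{\nu\le c\}$ is open.

Fix a geometric fibre $C$, with full normalization $\hat C$. Apply Proposition 5.1 successively at all nodes. This writes $\mathcal O_{\mathcal T(C)}$ as an iterated extension of complexes $R\gamma_{J*}\mathcal O[-|J|]$. Here $J$ is a set of nodes, and $\gamma_J:\mathrm{Gr}_J\to\mathcal T(C)$ is defined on a product of Grassmann bundles over $\mathrm{Bun}_n(\hat C)$, with quotients of rank $n-1$ at nodes in $J$ and rank $n$ elsewhere. So it suffices to estimate local cohomology on each $\mathrm{Gr}_J$.

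*Claim: for $c\ge0$, the local cohomology of $\gamma_J^*\mathcal L$ along $\{\nu>c\}$ vanishes.*

The torus $\prod_v\mathbb G_m$ of scalar automorphisms of $E$ acts on the fibres of $\mathrm{Gr}_J$. The Plücker coordinates are local sections of $\gamma_J^*\Theta$ coming from $\Theta(E)\otimes\bigotimes_q\bigwedge^{j_q}E_q$, where $q$ runs over the preimages of nodes. Such a coordinate has weight $-z$, where
$$z_v=\chi(E|_v)-\sum_{q\in v}j_q.$$

At a given point, the vectors $z$ of the nonvanishing coordinates have convex hull $\Delta(F)$. Indeed, this hull is a sum of segments parallel to differences of coordinate vectors. It is therefore determined by the minima of the functions $\sum_{v\subset D}z_v$. These minima equal $\chi(F^D)$, because $F^D$ is the kernel of the map from $E|_D$ to the quotients at the nodes.

We now use the argument of [Te2, §2] for this torus. Stratify by the point $z\in\Delta(F)$ closest to $w$, and consider a stratum with $\nu>0$. Let $\beta$ be the rational cocharacter with $\beta_v=(z_v-w_v)/a_v$.

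At a point of the stratum, invert all nonvanishing coordinates of $\beta$-weight $-\langle\beta,z\rangle$. In the resulting smooth affine chart of the fibre, the stratum is cut out by the functions of positive $\beta$-weight. It is smooth, its functions have weights at most zero, and its normal bundle is generated in negative weights. So the local cohomology of $\mathcal O$ has weights at most zero.

On this chart, $\gamma_J^*\mathcal L$ has a frame of weight $-\kappa\langle\beta,z-w\rangle=-\kappa\nu<0$. Hence the direct image of its local cohomology on $\mathrm{Bun}_n(\hat C)$ has no part of weight zero. The claim follows from (2.2).

Finally, put
$$U_j=\{\nu(F)\le j,\ H^1(F(M_j))=0\},$$
which is quasi-compact by Castelnuovo–Mumford regularity. On $\mathrm{Gr}_J$, the condition $\nu\le j$ bounds the multidegree of $E$, uniformly in $s$. The direct image of $E(-\sum q)$ is a subsheaf of $F$ of finite colength. So $H^1(F(M_j))\ne0$ implies $H^1(E(-\sum q)(M_j))\ne0$. By (2.3), for large $M_j$ this happens in codimension greater than $j+1$, uniformly in $s$. Choosing such $M_j$ increasing to infinity proves the lemma. ∎

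### Proof of Theorem A

**Base change.** The stack $U_j$ is flat over $R$, quasi-compact, and has affine diagonal. So its cohomology is computed, after every base change, by a Čech complex $\mathsf C_j$ of flat $R$-modules.

By Lemmas 6.1 and 2.5, for $j'\ge j>i$ and every $R$-module $M$, the map
$$H^i(\mathsf C_{j'}\otimes M)\to H^i(\mathsf C_j\otimes M)$$
is an isomorphism. Put $\mathsf C=R\Gamma(\mathcal T,\mathcal L)$. By (2.1), $H^i(\mathsf C)=H^i(U_j,\mathcal L)$ for $j>i$. Since $R$ has finite global dimension, we also get
$$\mathsf C\otimes_R^LB\simeq R\Gamma(\mathcal T_B,\mathcal L)\quad\text{for every $R$-algebra }B.\tag{6.1}$$

**Finite generation.** Fix $i<j$. For large $M$, the spaces $\operatorname{Hom}(F,\omega(M))^{\oplus N}$ form a vector bundle over $U_j$, and evaluation at any smooth point of the curve is surjective. The non-injective maps therefore have codimension at least $N-n+1$ in each fibre. Take $N>n+i$.

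Let $\mathcal Q$ be the projective $R$-scheme of subsheaves $F\subset\omega(M)^{\oplus N}$ that have flat quotient, rank $n$ on each component, and the fixed Euler characteristic. It maps to $\mathcal T$, and $\mathcal Q|_{U_j}$ is the injective locus in the vector bundle above.

Pullback of cohomology to a vector bundle is injective. By depth, restriction to the injective locus is injective on $H^i$. So the composite
$$H^i(\mathcal T,\mathcal L)\to H^i(\mathcal Q,\mathcal L)\to H^i(\mathcal Q|_{U_j},\mathcal L)$$
is injective. The middle module is finitely generated, and hence so is $H^i(\mathsf C)$.

**Conclusion.** By §5 and (6.1), $\mathsf C\otimes^Lk(\mathfrak m)$ is concentrated in degree zero for every maximal ideal $\mathfrak m$. Apply Nakayama's lemma successively to a regular system of parameters at $\mathfrak m$. This gives $H^i(\mathsf C)=0$ for $i>0$. Then $\operatorname{Tor}_1(H^0(\mathsf C),k(\mathfrak m))=0$, so $H^0(\mathsf C)$ is projective.

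By (6.1) and Proposition 4.1, the vanishing, projectivity and base change statements hold for every family pulled back from such an $S$. Every family is of this form étale locally, after adding sections of weight zero. Étale descent gives the general case. The rank is constant because $\overline{\mathcal M}_{g,m}$ over $\mathbb Z$ is connected. ∎

### Proof of Corollary C

Vanishing was proved in §3.4. By (3.8) and Theorem A, the dimension is independent of the curve and of the characteristic. Over $\mathbb C$ it is given by the stated Verlinde formula [BL]. The last assertion is (3.8). ∎
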